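\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathcal R}
\newcommand{\LA}{\mathrm{LA}}
\newcommand{\LAP}{\mathrm{LAP}}
\newcommand{\LAPr}{\mathrm{LAP}_{\mathrm{ring}}}
\newcommand{\VL}{\mathrm{V\#L}}
\newcommand{\VPL}{\mathrm{V{\oplus}L}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}

\title[Linear algebra from path counting]{A derivation of linear algebra from path counting and its applications to proof complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Combinatorial proofs of determinant identities pair off exponentially many words. Soltys and Cook asked whether these identities follow from path counting alone, that is, whether they are provable in their theory $\LAP$ of matrix powering. We show that $\LAP$ proves the Cayley--Hamilton theorem, the cofactor expansion, the multiplicativity of the determinant and the implication $AB=I\Rightarrow BA=I$. Hence so do the arithmetic theories $\VL$ and $\VPL$, which answers a question of Cook and Fontes. The determinant identities are derived, more generally, for right-quantum matrices over any ring. We also answer a second question of Soltys and Cook: their theory $\LA$, which has no powering, does not prove $AB=I\Rightarrow BA=I$.
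\end{abstract}

\maketitle

\section{Introduction}

An entry of a power of a matrix is a sum over lattice paths. Much of combinatorial linear algebra grows out of this observation, and it is natural to ask whether anything else is needed. Can the theory of determinants be deduced from the recursion $A^{n+1}=A^nA$ for paths, by manipulating sums of polynomially many terms?

\medskip

Paths are known to suffice for \emph{computing} the determinant. By Foata's first fundamental transformation \cite{foata,cf}, the series $1/\det(I-A)$ enumerates certain sequences of closed paths. Konvalinka and Pak \cite{kp} extended this to the right-quantum matrices of \cite{glz}, also called Manin matrices \cite{cfr}, and Konvalinka \cite{kon} used a generalization of the transformation to obtain the right-quantum matrix inverse formula and Jacobi ratio theorem. The same path sequences underlie the algorithms of Berkowitz \cite{ber} and Chistov \cite{chi}, see also \cite{mv}. Recently Pak and Soskin \cite{ps} showed that the right-quantum determinant has an algebraic branching program of polynomial size. However, the usual \emph{proofs} of these formulas involve sums over all permutations, involutions on all words, or inductions over all minors.

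\medskip

Soltys and Cook \cite{sc} made the question precise. They introduced a theory $\LA$ of finite sums and matrix products, and its extension $\LAP$ by matrix powers. They showed that the Cayley--Hamilton theorem, the cofactor expansion and the axioms for the determinant are equivalent in $\LAP$, and proved them in a stronger theory, whose induction hypotheses may quantify over matrices. They left open whether $\LAP$ proves these statements, and they asked for a proof that $\LA$ does not prove $AB=I\Rightarrow BA=I$. This implication is a standard candidate for a hard propositional tautology, see \cite{bbp,su}. Cook and Fontes \cite{cof} asked the first question again for the theories $\VL$ and $\VPL$, which correspond to the complexity classes for which the determinant over $\Z$ and over $\F_2$ is complete. Hrube\v s and Tzameret \cite{ht} found short proofs of the determinant identities using circuits of depth $O(\log^2n)$, and Tzameret and Cook \cite{tc} formalized these in the theory $\mathrm{VNC}^2$. To our knowledge these are the best previous results. They use the class $\mathrm{NC}^2$, which is not known to reduce to the determinant.

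\medskip

This paper settles both questions. The main result (Theorem \ref{main1}), proved in Section \ref{proof}, derives the Cayley--Hamilton theorem from path counting. It uses no division, and it needs only the right-quantum relations in place of commutativity. As applications, we derive by the same means:
\begin{itemize}
\item the right-quantum cofactor expansion and matrix inverse formula (Theorem \ref{matinv1}) in Section \ref{matinv},
\item the right-quantum Jacobi ratio theorem and product formula (Theorems \ref{jacobi1} and \ref{jacobi2}) in Section \ref{jacobi},
\item the classical determinant identities in $\LAP$, $\VL$ and $\VPL$ (Theorem \ref{main2}), and the solvability criterion for linear systems (Corollary \ref{jacobi3}), also in Section \ref{jacobi}.
\end{itemize}
The identities themselves are known; what is new is that they have such proofs. In Section \ref{without} we show that paths cannot be dispensed with (Theorem \ref{main3}).

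\medskip

The method is to deform $A$ to the matrix of a single descending path. For the deformed matrix, one column of the Cayley--Hamilton identity implies all the others, so an induction along one chain of submatrices is enough. Expanding around a fixed matrix goes back to Strassen \cite{str}. It is used in \cite{ht,tc}, and Kaltofen \cite{kal} expands around a matrix with a cyclic vector in order to compute determinants without division.

\section{Notation and the main theorems} \label{main}

We first recall the theories of \cite{sc}. There are three sorts of objects: \emph{indices}, \emph{scalars} and \emph{matrices}. Terms are built from variables as follows.
\begin{itemize}
\item Indices have $0,1,+,\cdot$, truncated subtraction, quotient and remainder, and they are ordered by $\leq$. Scalars have the field operations.
\item For a matrix $A$ we can form its numbers of rows and columns, its entry $a_{ij}$ (zero if $i$ or $j$ is out of range), and the sum of its entries.
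\item An index or a scalar can be defined by cases. The condition must be a Boolean combination of equalities and inequalities between indices.
\item If $\tau(i,j)$ is a scalar term and $m,n$ are index terms, then $(\tau(i,j))_{m\times n}$ is a matrix term, called a \emph{constructed matrix}.
\end{itemize}
The theory $\LA$ has the basic universal axioms of arithmetic for indices, the field axioms for scalars, the defining equations for cases and constructed matrices, and the recursive equations for the sum. Matrices with the same size and entries are equal. Finally, there is induction,
\begin{equation} \label{ind}
\varphi(0)\wedge\forall i\,\bigl(\varphi(i)\Rightarrow\varphi(i+1)\bigr)\ \Longrightarrow\ \varphi(n),
\end{equation}
for \emph{quantifier-free} formulas $\varphi$, which may contain parameters. The theory $\LAP$ has in addition the operation $A^n$, with the axioms
$$A^0=I,\qquad A^{n+1}=A^nA.$$
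Denote by $\LAPr$ the weaker theory in which there is no inversion of scalars, and the scalars are only assumed to form an associative ring with $1$.

\medskip

In \cite{sc} the theories are presented as quantifier-free sequent calculi. We use the first-order versions, which have the same quantifier-free theorems by free-cut elimination. By the completeness theorem, a statement is provable if and only if it holds in every model. The indices of a model need not be ordinary integers, so \eqref{ind} is the only induction on indices that we may use.

\medskip

For a matrix $A=(a_{ij})_{m\times m}$, write
$$Q^{ij}_{kl}(A)=a_{ik}a_{jl}-a_{jk}a_{il}.$$
The matrix is \emph{right-quantum} if $Q^{ij}_{kk}(A)=0$ and $Q^{ij}_{kl}(A)+Q^{ij}_{lk}(A)=0$ for all $i,j,k,l$. In terms of commutators,
\begin{equation} \label{rq}
[a_{ik},a_{jk}]=0,\qquad [a_{ik},a_{jl}]+[a_{il},a_{jk}]=0.
\end{equation}
Every matrix over a commutative ring is right-quantum. The property is preserved by taking submatrices, by permuting rows or columns, and by multiplying by a central scalar. It is also preserved if we replace a column by an integer combination of columns and unit vectors. If $A$ and $B$ are right-quantum and the entries of $A$ commute with those of $B$, then $A+B$ is right-quantum.

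\medskip

As in \cite{kp,kon}, think of $a_{ij}$ as a step from height $i$ to height $j$. Let $A_k$ be the submatrix with rows and columns $k,\ldots,m$, which keep their labels, and let $t$ be a central variable. The entries of
$$C^k=(I-tA_k)^{-1}=\sum_{n\geq0}t^n(A_k)^n$$
enumerate the paths that never go below height $k$; here the superscript on $C$ is a label. Put
\begin{equation} \label{deff}
f_k=1-ta_{kk}-t^2\sum_{i,j>k}a_{ki}\,C^{k+1}_{ij}\,a_{jk},\qquad F_k=f_mf_{m-1}\cdots f_k,
\end{equation}
and $F_{m+1}=1$. Thus $1-f_k$ enumerates the non-empty paths from $k$ to $k$ that stay above $k$ in between. Write $F_1=\sum_d\chi_d(A)t^d$, and define
$$\det A=(-1)^m\chi_m(A),\qquad \adj A=(-1)^{m-1}\sum_{d=0}^{m-1}\chi_d(A)\,A^{m-1-d}.$$
The empty matrix has determinant $1$. We will see that these expressions are terms of $\LAPr$, and that in the commutative case they provably agree with those of \cite{sc}.

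\begin{exm}
For $m=2$ and $A$ right-quantum, $a_{12}$ commutes with $a_{22}$, so
\begin{align*}
F_1&=(1-ta_{22})\bigl(1-ta_{11}-t^2a_{12}(1-ta_{22})^{-1}a_{21}\bigr)\\
&=1-t(a_{11}+a_{22})+t^2(a_{22}a_{11}-a_{12}a_{21}).
\end{align*}
By \eqref{rq}, the last coefficient equals $a_{11}a_{22}-a_{21}a_{12}$.
\end{exm}

By its definition $F_1$ is an infinite series. The main difficulty is to show that it terminates.

\begin{thm} \label{main1}
The theory $\LAPr$ proves that every right-quantum $m\times m$ matrix $A$ satisfies
$$\chi_d(A)=0\ \text{ for } d>m,\qquad\text{and}\qquad \sum_{d=0}^m\chi_d(A)\,A^{m-d}=0.$$
\end{thm}

\begin{thm} \label{main2}
The theory $\LAP$ proves the following for square matrices:
\begin{enumerate}
\item the Cayley--Hamilton theorem;
\item the cofactor expansion along every row and column;
\item $\det$ is multilinear and alternating in rows and columns, and $\det I=1$;
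\item $\det(AB)=\det A\cdot\det B$;
\item $AB=I\Rightarrow BA=I$.
\end{enumerate}
Of the field axioms, only those of a commutative ring are used. The same statements are provable in $\VL$ for matrices over $\Z$, and in $\VPL$ for matrices over $\F_2$.
\end{thm}

\begin{thm} \label{main3}
For every finite field $\F_q$ there is a model of $\LA$ with scalars $\F_q$ that contains square matrices $A,B$ with $AB=I$ and $BA\neq I$. Hence $\LA$ does not prove $AB=I\Rightarrow BA=I$, even if axioms fixing the characteristic are added.
\end{thm}

\section{Proof of Theorem \ref{main1}} \label{proof}

Fix a model $\R$ of $\LAPr$. An \emph{array} is a family of scalars $x(i_1,\ldots,i_r)$ given by a term with parameters, where $r$ is an ordinary integer and each $i_s$ ranges up to some index. Using quotients and remainders, we can store an array in a matrix. Therefore the statement
\begin{center}
\emph{$x(i_1,\ldots,i_r)=0$ whenever $i_1,\ldots,i_r$ satisfy given inequalities}
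\end{center}
is a single matrix equation, and it can serve as an induction hypothesis. All our inductions on indices are of this kind.

\medskip

Sums of arrays can be split, shifted, interchanged and multiplied out, in each case by induction on the number of terms. This gives the ring laws for matrices and the rules for block multiplication, as in \cite{sc}. Ordered products are also available. If $N$ has entries $x_1,x_2,\ldots$ just above the diagonal and zeros elsewhere, then $\pi(a,b)=(N^{b-a})_{ab}$ satisfies $\pi(a,a)=1$ and $\pi(a,b+1)=\pi(a,b)x_b$ for $a\leq b$. By induction, $\pi(a,b)\pi(b,c)=\pi(a,c)$.

\medskip

The first two lemmas allow us to use generating functions. A similar interpretation of polynomials in $\LAP$ appears in \cite{kk}.

\begin{lemma} \label{series}
For every index $T\geq1$, the truncated series over $\R$ form a model $\R[t]/(t^T)$ of $\LAPr$ with the same indices. The coefficients of the value of any term in this model are given by a term in $\R$.
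\end{lemma}

\begin{proof}
A scalar is an array $x(d)$, $0\leq d<T$, and a matrix is an array of matrices $X(d)$, $0\leq d<T$. Sums are taken coefficientwise, and products are convolutions. To define powers, let $\widehat X$ be the block matrix whose $(d,e)$ block is $X(e-d)$ for $d\leq e$ and $0$ otherwise. Let $X^n(d)$ be the $(0,d)$ block of $\widehat X^n$. The axioms for $\widehat X^n$ give $X^0=I$ and $X^{n+1}=X^nX$.

The second claim follows by induction on the construction of the term. It shows that constructed matrices exist. It also shows that an equation in the new structure is a quantifier-free formula in $\R$, so \eqref{ind} is inherited.
\end{proof}

If $X\equiv0 \pmod t$, then $X^n\equiv0\pmod{t^n}$ by induction, so $I-X$ has the two-sided inverse $\sum_{n<T}X^n$. Hence the coefficients of $C^k$, $f_k$ and $F_k$ are arrays in $\R$, with $k$ as one of the indices. Induction on the lengths of the powers and products shows that they do not depend on $T$. In particular, $\chi_d(A)$ is a term. From now on, an identity between series means an identity in $\R[t]/(t^T)$ for every $T$.

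\begin{lemma} \label{special}
Take a scalar or matrix term $\tau$, and substitute polynomials in $u$ over $\R$ for its scalar and matrix arguments. There is an index $\delta$ such that, for $T>\delta$, the value of $\tau$ in $\R[u]/(u^T)$ has degree at most $\delta$, and setting $u=1$ commutes with evaluating $\tau$.

In particular, if $\tau$ vanishes in $\R[u]/(u^T)$ for every $T$, then it vanishes in $\R$ at the arguments obtained by setting $u=1$.
\end{lemma}

\begin{proof}
We show by induction on the construction of $\tau$ that one $\delta$ works for all values of the index variables up to any given bound $b$. For such values, each index term is bounded by a polynomial in $b$ and the sizes of the arguments.

Entries, sums and cases do not raise the degree, and they commute with setting $u=1$. For a constructed matrix, apply the hypothesis to its entry, with $b$ enlarged to bound the size of the matrix. For a product, add the degree bounds; then nothing is truncated, so the sums of the coefficients multiply. Finally, suppose that $\deg X\leq\delta$, $n\leq b'$ and $T>(b'+1)\delta$. Induction on $n$ in $\R$ gives $\deg X^n\leq n\delta$ and $X^n|_{u=1}=(X|_{u=1})^n$.
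\end{proof}

The statement of the next lemma is known, see \cite{kon,cfr}. We need a proof that is valid in $\R$.

\begin{lemma} \label{inverse}
If $M$ is a right-quantum matrix over $\R[t]/(t^T)$ and $M\equiv I\pmod t$, then $C=M^{-1}$ is right-quantum.
\end{lemma}

\begin{proof}
Summing first over $l$, we get $\sum_{k,l}M_{ik}M_{jl}C_{lb}C_{ka}=\delta_{ia}\delta_{jb}$. Subtract the same equation with $i$ and $j$ interchanged. Since $M$ is right-quantum, the result is
$$\sum_{k<l}Q^{ij}_{kl}(M)\,Q^{lk}_{ba}(C)=\delta_{ia}\delta_{jb}-\delta_{ja}\delta_{ib}.$$
Let $w_{kl}$ be either $Q^{lk}_{aa}(C)$ or $Q^{lk}_{ab}(C)+Q^{lk}_{ba}(C)$. Then $\sum_{k<l}Q^{ij}_{kl}(M)w_{kl}=0$. For $i<j$ and $k<l$ we have $Q^{ij}_{kl}(M)\equiv\delta_{ik}\delta_{jl}\pmod t$. So if $w\equiv0\pmod{t^e}$, then $w\equiv0\pmod{t^{e+1}}$. By induction on $e$ we get $w=0$.
\end{proof}

Inverting $I-tA_k$ in block form gives, for $i,j>k$,
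\begin{equation} \label{block}
\begin{aligned}
C^k_{kk}&=f_k^{-1},& C^k_{kj}&=f_k^{-1}\,t\sum_{l>k}a_{kl}C^{k+1}_{lj},\\
C^k_{ik}&=t\sum_{l>k}C^{k+1}_{il}a_{lk}\,f_k^{-1},\qquad& C^k_{ij}&=C^{k+1}_{ij}+C^k_{ik}f_kC^k_{kj}.
\end{aligned}
\end{equation}
Define $Z^k=F_kC^k$. From $C^k(I-tA_k)=I$ we get
\begin{equation} \label{rec}
Z^k=F_kI+tZ^kA_k.
\end{equation}
If $A$ is right-quantum, then $C^k_{ik}$ commutes with $C^k_{kk}$ by Lemma \ref{inverse}, and hence with $f_k$. As $F_k=F_{k+1}f_k$, equations \eqref{block} then give
\begin{equation} \label{col}
Z^k_{kk}=F_{k+1},\qquad Z^k_{ik}=t\sum_{l>k}Z^{k+1}_{il}a_{lk}\quad(i>k).
\end{equation}
We want to show that $\deg F_k\leq m-k+1$ and $\deg Z^k\leq m-k$. By \eqref{col}, the bounds for $k+1$ imply the bound for one column of $Z^k$. We could reach the other columns by relabeling the heights, but then the induction would run through all $2^m$ principal submatrices. The deformation avoids this.

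\begin{proof}[Proof of Theorem \ref{main1}]
Let $J$ be the $m\times m$ matrix with $J_{l+1,l}=1$ and all other entries $0$. Put $E=A-J$. Fix indices $K\geq1$ and $L$. The matrix
$$B=J+uE$$
over $\R[u]/(u^K)$ is right-quantum, so \eqref{rec} and \eqref{col} hold for it. In this proof $F_k$ and $Z^k$ refer to $B$, and they are computed modulo $t^T$, where $T=L+2m(m+K+1)+2$. Denote their coefficients of $t^du^e$ by $F_k(d,e)$ and $Z^k(d,e)$, with the convention that these are zero for $e=-1$. By two applications of Lemma \ref{series}, they are arrays in $\R$.

For $1\leq k\leq m+1$ and $e<K$, consider the statement
\begin{multline*}
H(k,e):\qquad Z^k(d,e)=0\ \text{ and }\ F_k(d+1,e)=0\\
\text{whenever }\ m-k+1\leq d\leq L+2m(k+K-e).
\end{multline*}
It is trivial for $k=m+1$ and for $e=-1$. The assertion that $H(k,e)$ holds whenever $(m+1-k)+e<s$ is a matrix equation, so we may use induction on $s$. It is therefore enough to deduce $H(k,e)$ from $H(k+1,e)$, $H(k+1,e-1)$ and $H(k,e-1)$.

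Write $n=m-k+1$ and $\ell=L+2m(k+K-e)$. Write also $z_{ij}(d)=Z^k_{ij}(d,e)$ and $\phi(d)=F_k(d,e)$, and put $z_{i,m+1}(d)=0$. Let $n\leq d\leq\ell+2m$. By \eqref{col}, $H(k+1,e)$ and $H(k+1,e-1)$,
\begin{equation} \label{zero}
z_{ik}(d)=0\qquad(k\leq i\leq m).
\end{equation}
Next, take the coefficient of $t^{d+1}u^e$ in \eqref{rec}. The term $Z^k(d,e-1)E_k$ vanishes by $H(k,e-1)$, and multiplication by $J_k$ shifts the columns. Hence
\begin{equation} \label{shift}
z_{ij}(d+1)=\delta_{ij}\,\phi(d+1)+z_{i,j+1}(d)\qquad(k\leq i,j\leq m).
\end{equation}
Apply \eqref{shift} along the last row. For $n\leq d\leq\ell+m$ we obtain
$$\phi(d+1)=z_{mm}(d+1)=z_{m,m-1}(d+2)=\cdots=z_{mk}(d+n)=0,$$
where the last step is \eqref{zero}. In this range we may therefore drop $\phi$ from \eqref{shift}. For $n\leq d\leq\ell$ and all $i,j$ this gives
$$z_{ij}(d)=z_{i,j-1}(d+1)=\cdots=z_{ik}(d+j-k)=0.$$
Each of these two chains is an induction on the number of steps. This proves $H(k,e)$.

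Now take $k=1$. Since $L$ is arbitrary, for every $d\geq m$ the terms
$$\chi_{d+1}(B)\qquad\text{and}\qquad[t^d]Z^1=\sum_{r=0}^d\chi_r(B)\,B^{d-r}$$
vanish in $\R[u]/(u^K)$. Since $K$ is arbitrary, Lemma \ref{special} allows us to set $u=1$. Then $B$ becomes $A$, and the theorem follows.
\end{proof}

\section{Matrix inverse formula} \label{matinv}

Write $A^{ij}$ for the matrix $A$ with row $i$ and column $j$ removed.

\begin{thm} \label{matinv1}
The theory $\LAPr$ proves the following for every right-quantum matrix $A$.
\begin{enumerate}
\item We have $\det(I-tA)=F_1$, that is,
$$\frac1{\det(I-tA)}=C^1_{11}C^2_{22}\cdots C^m_{mm}.$$
\item Exchanging two rows or two columns changes the sign of $\det A$.
\item We have $(\adj A)_{ji}=(-1)^{i+j}\det A^{ij}$, and
$$\sum_i(-1)^{i+j}\det A^{ij}\cdot a_{il}=\delta_{jl}\det A.$$
\item For all $i,j$,
$$\left(\frac1{I-tA}\right)_{ij}=(-1)^{i+j}\,\frac1{\det(I-tA)}\cdot\det(I-tA)^{ji}.$$
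\end{enumerate}
\end{thm}

Part (1) is the path form of the right-quantum MacMahon master theorem \cite{kp}, and part (4) is the matrix inverse formula of \cite{kon}. For an ordinary matrix, repeated use of (3) with $j=l=m$ shows that our determinant is the usual $\sum_\pi\operatorname{sgn}(\pi)\,a_{\pi(1)1}\cdots a_{\pi(m)m}$.

\begin{proof}
Theorem \ref{main1} and the definition of $\adj$ give
\begin{equation} \label{adj}
\adj A\cdot A=\det A\cdot I.
\end{equation}
Also $\adj A=(-1)^{m-1}[t^{m-1}]Z^1$. By \eqref{block}, the first row of $Z^1$ consists of $F_2$ and the series $tF_2\sum_{l>1}a_{1l}C^2_{lj}$ for $j>1$. Hence
\begin{equation} \label{corner}
(\adj A)_{11}=\det A^{11},
\end{equation}
and the first row of $\adj A$ does not depend on the first column of $A$.

Let $M\equiv I\pmod t$ be a right-quantum matrix over $\R[t]/(t^T)$. Apply \eqref{adj} and \eqref{corner} to $M_k$ in this model. We get
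\begin{equation} \label{pivot}
\det M_k\cdot(M_k^{-1})_{kk}=\det M_{k+1}.
\end{equation}
By downward induction on $k$, the choice $M=I-tA$ gives (1), and the choice $M=I$ gives $\det I=1$.

Next we show that $F_1$ is unchanged if the heights $k$ and $k+1$ are interchanged in both rows and columns. This is the basic case of the independence of the ordering in \cite[Theorem 2.1]{kon}. The factors $f_l=(C^l_{ll})^{-1}$ with $l\neq k,k+1$ do not change. By \eqref{block} and Lemma \ref{inverse},
$$(f_{k+1}f_k)^{-1}=C^k_{kk}\bigl(C^k_{k+1,k+1}-C^k_{k+1,k}f_kC^k_{k,k+1}\bigr)=Q^{k,k+1}_{k,k+1}(C^k).$$
The interchange turns this into $Q^{k+1,k}_{k+1,k}(C^k)$, which has the same value because $C^k$ is right-quantum.

Move the height $j$ to the first position, one step at a time. The intermediate matrices form an array, so by induction the $\chi_d$ do not change, and $\adj A$ is merely relabeled. It follows that, among right-quantum matrices, row $j$ of $\adj A$ does not depend on column $j$ of $A$. Write $A[j\leftarrow v]$ for $A$ with column $j$ replaced by $v$. If this matrix is also right-quantum, then \eqref{adj} gives
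\begin{equation} \label{linear}
\det A[j\leftarrow v]=\sum_i(\adj A)_{ji}\,v_i.
\end{equation}
By \eqref{linear} and \eqref{adj}, negating a column negates the determinant, and adding or subtracting another column preserves it. An exchange of two columns consists of three such additions and one negation. An exchange of adjacent rows is an interchange of heights followed by an exchange of columns. Any exchange of rows is an explicit sequence of an odd number of adjacent exchanges. This proves (2).

Take the unit vector $v=e_i$ in \eqref{linear}, and move row $i$ and column $j$ of $A[j\leftarrow e_i]$ to the first position. This multiplies the determinant by $(-1)^{i+j}$. The new matrix has first column $e_1$, so its determinant is $\det A^{ij}$ by \eqref{adj} and \eqref{corner}. This proves the first formula in (3), and the second is then \eqref{adj}. Finally, apply (3) to $I-tA$ and multiply on the right by $(I-tA)^{-1}$ to obtain (4).
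\end{proof}

\section{Jacobi ratio theorem and the product formula} \label{jacobi}

The theories have no variables for sets of indices, so we state the Jacobi ratio theorem in terms of bordered matrices.

\begin{thm} \label{jacobi1}
The theory $\LAPr$ proves the following. If
$$N=\begin{pmatrix}X&U\\V&M\end{pmatrix}$$
is right-quantum, $X$ and $M$ are square, and $(I-M)^n=0$ for some $n$, then
$$\det N=\det M\cdot\det(X-UM^{-1}V).$$
\end{thm}

To recover the form in \cite{kon}, take $M=I-tA$ and $X=0$, and let $U$ and $-V$ be the $0$--$1$ matrices that select some rows and some columns. The last factor is then a minor of $(I-tA)^{-1}$, and for ordinary matrices $\det N$ is the signed complementary minor of $I-tA$.

\begin{proof}
Suppose first that $N$ is a matrix over $\R[u]/(u^T)$ with $N\equiv I\pmod u$. Put $S=X-UM^{-1}V$, and let $r$ be its size. The matrix $S^{-1}$ is the upper left block of $N^{-1}$, so $S$ is right-quantum by two applications of Lemma \ref{inverse}. In the same way, $S_k^{-1}$ is the upper left block of $N_k^{-1}$ for $k\leq r$. Hence $(S_k^{-1})_{kk}=(N_k^{-1})_{kk}$, and this element is invertible. Downward induction on $k$, starting from $k=r+1$ and using \eqref{pivot}, gives $\det N_k=\det M\cdot\det S_k$.

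In general, write $M^{-1}=\sum_{d<n}(I-M)^d$, so that the claim becomes an equation between terms. The matrix $I+u(N-I)$ satisfies the hypotheses with the same $n$. We have just proved the equation for this matrix in every $\R[u]/(u^T)$. Set $u=1$ by Lemma \ref{special}.
\end{proof}

\begin{thm} \label{jacobi2}
The theory $\LAPr$ proves that if $A$ and $B$ are right-quantum $m\times m$ matrices, and the entries of $A$ commute with those of $B$, then $\det(AB)=\det A\cdot\det B$.
\end{thm}

\begin{proof}
By \eqref{rq}, the matrices
$$N=\begin{pmatrix}0&A\\-B&I\end{pmatrix},\qquad N'=\begin{pmatrix}B&I\\0&A\end{pmatrix}$$
are right-quantum. Theorem \ref{jacobi1} gives $\det N=\det(AB)$. For $i=1,\ldots,m$ in turn, negate column $i$ and exchange rows $i$ and $m+i$. This transforms $N$ into $N'$. Each step preserves the determinant, and the intermediate matrices form an array, so $\det N=\det N'$.

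Since $N'$ is block triangular, its factors $f_k$ are those of $B$ for $k\leq m$ and those of $A$ for $k>m$. So the series $F_1$ for $N'$ is the series for $A$ multiplied by the series for $B$. Both have degree at most $m$ by Theorem \ref{main1}. Comparing the coefficients of $t^{2m}$ gives $\det N'=\det A\cdot\det B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Assume that the scalars commute. In \cite{sc}, the characteristic polynomial is defined by Berkowitz's product of Toeplitz matrices, whose entries are the coefficients of the $f_k$. This product carries out the recursion $F_k=f_kF_{k+1}$, discarding at each stage the terms of degree greater than $m-k+1$. By Theorem \ref{main1} applied to $A_k$, the discarded terms are zero. So downward induction on $k$ shows that the characteristic polynomial, determinant and adjoint of \cite{sc} agree with ours.

The series $f_k$ are invariant under transposition, so it is enough to treat columns. Statements (1)--(4) now follow from Theorems \ref{main1}, \ref{matinv1} and \ref{jacobi2} and equations \eqref{adj} and \eqref{linear}. If $AB=I$, then $\det A\cdot\det B=1$, so $B'=\det B\cdot\adj A$ is a left inverse of $A$. Then $B'=B'AB=B$, which proves (5).

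Cook and Fontes \cite{cof} interpret $\LAP$, with the axioms of an integral domain in place of the field axioms, in $\VL$ with scalars $\Z$ and in $\VPL$ with scalars $\F_2$. Their interpretations take theorems to theorems. This gives the last claim.
\end{proof}

Linear systems can now be handled by Mulmuley's argument \cite{mul}, which Ken and Kuroda \cite{kk} formalized assuming the product formula. We include a short version.

\begin{cor} \label{jacobi3}
The theory $\LAP$ proves that for every matrix $A$ there is a matrix $X$ with $AXA=A$. Hence it proves that either $Ax=b$ has a solution, or some row vector $y$ satisfies $yA=0$ and $yb\neq0$.
\end{cor}

\begin{proof}
Replacing $A$ by $\left(\begin{smallmatrix}0&A\\A^{\mathsf T}&0\end{smallmatrix}\right)$, we may assume that $A$ is symmetric, say of size $m$. Put $\Delta=\diag(u,u^2,\ldots,u^m)$ and $B=\Delta A$. We work in $\R[u]/(u^T)$, with $T$ so large that none of the polynomials below is truncated (Lemma \ref{special}). Note that a non-zero array has a last non-zero entry, by induction on the statement that all entries after a given position vanish.

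We claim that $B^2w=0$ implies $Bw=0$ for a polynomial vector $w$. Write $z=Aw=\sum_dz(d)u^d$, so that $A\Delta z=0$. If $z\neq0$, take $d$ maximal with $z(d)\neq0$, and then $i$ maximal with $z_i(d)\neq0$. The coefficient $\zeta$ of $u^{d+i}$ in $\Delta z$ has entries $\zeta_j=z_j(d+i-j)$, which vanish for $j<i$. Since $A\zeta=0$, we get the contradiction
$$0=w(d)^{\mathsf T}A\zeta=z(d)^{\mathsf T}\zeta=z_i(d)^2.$$

Take $r\leq m$ maximal with $\chi_r(B)\neq0$, and put $W=\sum_{d\leq r}\chi_d(B)B^{r-d}$. Theorem \ref{main1} gives $B^{m-r}W=0$. By the claim and downward induction on the exponent, $BW=0$. Thus $\chi_r(B)B=BYB$, where $Y=-\sum_{d<r}\chi_d(B)B^{r-d-1}$. Cancelling $\Delta$ on the left gives $\chi_r(B)A=A(Y\Delta)A$. Compare the coefficients of a power of $u$ that occurs in $\chi_r(B)$, and divide by its coefficient there, to obtain $X$.

For the second statement, either $x=Xb$ is a solution, or some row of $I-AX$ is a suitable $y$.
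\end{proof}

\section{Linear algebra without paths} \label{without}

In this section we prove Theorem \ref{main3}. Soltys and Urquhart \cite{su} observed that $AB=I\Rightarrow BA=I$ implies the pigeonhole principle. This reduces the theorem to a lower bound for bounded-depth Frege proofs with modular gates. We will need much less, because over a finite field every term of $\LA$ is a polynomial of bounded degree in the entries of its arguments.

\medskip

Take variables $x_{ij}$ with $1\leq i\leq n+1$ and $1\leq j\leq n$. A \emph{polynomial} will mean an element of $\F_q[x_{ij}]/(x_{ij}^2-x_{ij})$, and its degree is that of its multilinear representative. For a set $\Gamma$ of polynomials, let $[\Gamma]_D$ be the smallest vector space that contains the members of $\Gamma$ of degree at most $D$, and that contains $x_{ij}g$ whenever it contains $g$ and $\deg g<D$. If $g\in[\Gamma]_D$ and $\deg g+\deg h\leq D$, then $gh\in[\Gamma]_D$. Let $\Pi$ consist of the polynomials
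$$1-\sum_jx_{ij},\qquad x_{ij}x_{i'j}\quad(i\neq i'),\qquad x_{ij}x_{ij'}\quad(j\neq j').$$
They express that $n+1$ pigeons sit in distinct holes, of which there are $n$. Razborov \cite{raz} proved that, over any field, every polynomial calculus refutation of $\Pi$ has degree at least $n/2+1$. In our notation this gives
\begin{equation} \label{razborov}
1\notin[\Pi]_D\qquad\text{for }D\leq n/2.
\end{equation}
The next lemma is a variant of the splitting argument of \cite{cei}.

\begin{lemma} \label{decide}
Suppose that $1\notin[\Gamma]_D$, and that $g_1,\ldots,g_L$ have degree at most $e$, where $qe\leq D$. Then $1\notin[\Gamma']_{D-qe}$ for some set $\Gamma'$ obtained from $\Gamma$ by adding either all of $g_1,\ldots,g_L$, or a single polynomial $g_l-c$ with $c\in\F_q\setminus\{0\}$.
\end{lemma}

We say that $\Gamma'$ \emph{decides} the list, positively in the first case and negatively in the second. Note that the loss in degree does not depend on $L$.

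\begin{proof}
Suppose that no choice of the second kind works. Fix $l$ and $c\neq0$, and put $h_c=1-(g_l-c)^{q-1}$, so that $h_c(g_l-c)=0$. Consider the space of all $g$ with $\deg g\leq D-qe$ and $h_cg\in[\Gamma]_D$. It has the two properties that define $[\Gamma\cup\{g_l-c\}]_{D-qe}$, so it contains $1$. Thus $h_c\in[\Gamma]_D$. It follows that $g_l=\sum_{c\neq0}c\,h_c$ lies in $[\Gamma]_D$ for every $l$. So adding all the $g_l$ to $\Gamma$ does not change $[\Gamma]_D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We use forcing in the style of Paris and Wilkie \cite{pw}. Let $\N^*$ be a countable proper elementary extension of $(\N,+,\cdot)$, and fix an infinite $n\in\N^*$. Objects coded in $\N^*$ are called \emph{internal}. Statement \eqref{razborov} and Lemma \ref{decide} hold for internal objects.

Call $d\in\N^*$ \emph{small} if $d^s<n$ for all $s\in\N$. Small numbers are closed under sums and products. The indices of our model are the $i\in\N^*$ with $i\leq n^s$ for some $s\in\N$. The logarithm of a positive index is small. A \emph{list} will mean an internal sequence of polynomials with a small common bound on their degrees. A \emph{formal matrix} is a list arranged as a matrix whose dimensions are indices.

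Terms of $\LA$ can be evaluated on indices, polynomials of small degree and formal matrices, if we interpret $g^{-1}$ as $g^{2q-3}$. The value of an index term depends only on the indices and the dimensions. Induction on terms shows the following: once the scalar and matrix arguments are fixed and the index variables are bounded by an index, the value of a term is an internal function of the index variables, with a small bound on the degrees.

Consequently, let $\varphi(i)$ be a quantifier-free formula with such parameters, and let $i$ range up to an index $b$. Each scalar or matrix equation in $\varphi(i)$ amounts to a comparison of dimensions and the vanishing of a list, namely the list of differences of entries. These lists depend internally on $i$ and have a small common degree bound. Deciding them assigns a truth value to $\varphi(i)$.

\medskip

\emph{The construction.} A \emph{condition} is a pair $(\Gamma,D)$ such that $\Gamma\supseteq\Pi$ is the set of members of a list, $\lfloor n/2\rfloor-D$ is non-negative and small, and $1\notin[\Gamma]_D$. Start with the condition $(\Pi,\lfloor n/2\rfloor)$. We build an ordinary sequence of conditions, with $\Gamma$ increasing and $D$ non-increasing, by carrying out each of the following countably many tasks in turn.
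\begin{itemize}
\item[(a)] Given a list, decide it by Lemma \ref{decide}.
\item[(b)] Given $\varphi$ with its parameters and an index $b$, decide the lists for $\varphi(0)$ and $\varphi(b)$. If the resulting values are true and false respectively, decide the lists at the midpoint, and continue bisecting until we find $i$ with $\varphi(i)$ true and $\varphi(i+1)$ false.
\end{itemize}
The procedure in (b) is internal if we always take the first choice allowed by Lemma \ref{decide}. It applies the lemma $O(\log(b+2))$ times with one small value of $e$. So the total loss in $D$ is small, and the result is again a condition. Let $\Gamma_\infty$ be the union of the sets $\Gamma$ in the sequence.

\medskip

\emph{The model.} Apply (a) to lists of length one. For each polynomial $g$ of small degree we get some $v(g)\in\F_q$ with $g-v(g)\in\Gamma_\infty$. No space $[\Gamma]_D$ in the sequence contains a non-zero constant. Therefore $v(g)$ is unique, and $v(g)=c$ whenever $g-c\in[\Gamma]_D$ for all sufficiently late conditions. It follows that $v$ is $\F_q$-linear. It is also multiplicative, since $gh-cc'=(g-c)h+c(h-c')$. Moreover, for every list,
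\begin{equation} \label{sum}
v(g_l)=0\ \text{ for all } l\quad\Longrightarrow\quad v\Bigl(\sum_lg_l\Bigr)=0.
\end{equation}
Indeed, such a list cannot have been decided negatively, so all its members belong to one set $\Gamma$ of the sequence.

Take $\F_q$ as the scalars. As the matrices take the formal matrices, identifying two of them if they have the same dimensions and $v$ agrees on corresponding entries. Define the entries of a matrix, and their sum, by applying $v$ to the formal entries and to their formal sum. By \eqref{sum}, the sum is well defined. By induction on terms, the value of every term is then obtained by applying $v$ to its formal value. In particular, constructed matrices exist.

The axioms for indices and scalars hold. The defining equations for cases, constructed matrices and sums hold already for the formal values. Matrices with the same size and entries are equal by definition. The truth values assigned in (b) are the actual truth values in the model. So if $\varphi(0)$ is true and $\varphi(b)$ is false, then $\varphi(i)\Rightarrow\varphi(i+1)$ fails for some $i$. This is \eqref{ind}, and we have a model of $\LA$.

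Let $A$ be the matrix $(x_{ij})$ with a zero column appended, and let $B=A^{\mathsf T}$. Since $v$ vanishes on $\Pi$, statement \eqref{sum} gives
$$(AB)_{ii'}=v\Bigl(\sum_jx_{ij}x_{i'j}\Bigr)=\delta_{ii'}.$$
Thus $AB=I$, while the last row of $BA$ is zero. We have now found such models in every positive characteristic, and the compactness theorem gives one in characteristic zero.
\end{proof}

\section{Final remarks}

The other side of the MacMahon master theorem, the sum over ordered sequences in \cite{kp,kon}, has the permanent among its coefficients. One does not expect it to be expressible by terms of $\LAP$. This is why Theorem \ref{matinv1} contains only the path form.

\medskip

The proof of Theorem \ref{main1} uses the right-quantum relations only through the fact that the entries in the first column of $(I-tB_k)^{-1}$ commute. For commutative matrices, Lemma \ref{inverse} can be omitted.

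\medskip

The proof of Theorem \ref{main3} depends on the rule of \cite{sc} that definitions by cases test only indices. If they could test matrix equations, terms would no longer have bounded degree, and our argument would not apply.

\medskip

We do not decide whether the propositional form of $AB=I\Rightarrow BA=I$ has Frege proofs of polynomial size. Our upper bound uses matrix powers, which are not known to have formulas of polynomial size. Our lower bound uses the pigeonhole principle, which has short Frege proofs.

\end{document}
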